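\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dis}{dis}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}

\title{Almost-isometric rigidity without curvature or volume hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a negatively curved symmetric space of dimension $n\geq 3$. We prove that if the universal cover of an arbitrary closed Riemannian $n$-manifold is almost-isometric to $S$, then it is isometric to $S$. We also prove that a proper geodesic space which is quasi-isometric to $S$ and has a geometric group action is either almost-isometric to a rescaling of $S$, or has a lattice as its group of almost-isometries. As an application, compact quotients of $S$ are marked length spectrum rigid among all Riemannian metrics.
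\end{abstract}
\maketitle

\section{\bf Introduction}

An \emph{almost-isometry} is a coarsely onto map which changes distances by a bounded amount. Such a map is blind to local geometry. For periodic metrics, however, local discrepancies can accumulate along long geodesics, and one may hope to recover a metric from its almost-isometry class.

For \emph{equivariant} almost-isometries in negative curvature, this hope is the Marked Length Spectrum (MLS) Conjecture, as reformulated by Furman \cite{Fu}. The conjecture holds for surfaces \cite{Cr,Ot} and for nearby metrics \cite{GL}. By work of Hamenst\"adt \cite{Ha} and Besson--Courtois--Gallot \cite{BCG}, it also holds when one of the two negatively curved metrics is locally symmetric. It is open in general. A recent account is given by Cossarini and Sabourau \cite{CS}, who prove an area inequality on surfaces in which one of the metrics is arbitrary.

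Kar, Lafont and Schmidt \cite{KLS} dropped equivariance, and asked the following.

\begin{ques}\label{q1}
Suppose two negatively curved metrics on a closed manifold have almost-isometric lifts to the universal cover. Must the lifts be isometric?
\end{ques}

Their main theorem \cite[Theorem 1.1]{KLS} obtains an isometric embedding from an almost-isometry of CAT($-1$) spaces under two hypotheses. One space must be \emph{AI-rigid}, meaning that all its almost-isometries lie at bounded distance from isometries, and the other must be MLS-rigid. For a negatively curved locally symmetric metric $g_0$, they prove rigidity against a second metric $g$ in two situations: when $g_0$ is quaternionic or Cayley hyperbolic and $g$ is negatively curved \cite[Corollary 1.2]{KLS}, and when $Vol(g)\leq Vol(g_0)$ \cite[Corollary 1.6]{KLS}. On surfaces some hypothesis is needed, because Lafont, Schmidt and van Limbeek \cite{LSvL} showed that negatively curved metrics of equal entropy have almost-isometric lifts.

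In higher dimensions we show that none is needed. Throughout, $S$ is a \emph{negatively curved symmetric space of dimension $n\geq 3$}, with any scaling of its metric. Manifolds are smooth and connected.

\begin{thm}\label{main}
Let $M$ be any closed Riemannian $n$-manifold. Then $\tilde M$ is almost-isometric to $S$ if and only if it is isometric to $S$.
\end{thm}

Nothing is assumed about the curvature, conjugate points, volume or topology of $M$. The real and complex hyperbolic spaces, which are not AI-rigid, are included. If $M$ is negatively curved, the theorem can be assembled from quasi-isometric rigidity, absolute continuity of quasiconformal maps, and \cite{Fu,Ha,BCG}. The difficulty in general is that an almost-isometry only sees minimizing geodesics, and these might avoid much of $M$. To our knowledge, even the equivariant case is new. It removes the curvature hypothesis from Hamenst\"adt's theorem. Write $\mathcal L_M(\gamma)$ for the least length of a loop freely homotopic to $\gamma$.

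\begin{cor}\label{mls}
Let $M_0$ be a closed manifold covered by $S$, and let $M$ be any closed Riemannian $n$-manifold. Every isomorphism $\rho:\pi_1(M)\to\pi_1(M_0)$ with $\mathcal L_{M_0}\circ\rho=\mathcal L_M$ is induced by an isometry.
\end{cor}

Background material is collected in Section \ref{prelim}, and these two results are proved in Section \ref{sec-main}. Our second theorem takes the place of the AI-rigidity hypothesis, and it applies to spaces which need not be manifolds or CAT($-1$). Let $AI(X)$ be the group of almost-isometries of $X$ modulo bounded distance.

\begin{thm}\label{dichotomy}
Let $\Gamma$ act geometrically on a proper geodesic space $X$ quasi-isometric to $S$. Exactly one of the following holds.
\begin{enumerate}
\item There are a geometric $\Gamma$-action on $S$ and a coarsely equivariant almost-isometry from $X$ to a rescaling of $S$.
\item $AI(X)$ is isomorphic to a uniform lattice in $\Isom(S)$, and the homomorphism $\Gamma\to AI(X)$ has finite kernel and finite index image.
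\end{enumerate}
\end{thm}

The next two corollaries concern pairs of metrics neither of which need be symmetric. By geometrization, they cover all closed negatively curved $3$-manifolds.

\begin{cor}\label{virtual}
Let $M_1,M_2$ be closed Riemannian $n$-manifolds, each homotopy equivalent to a closed manifold covered by $S$, and let $\phi:\tilde M_1\to\tilde M_2$ be an almost-isometry. Either the $\tilde M_i$ are isometric symmetric spaces, or $\phi$ is coarsely equivariant for an isomorphism between finite index subgroups of the $\pi_1(M_i)$. In particular, in dimension three the MLS Conjecture implies a positive answer to Question \ref{q1}.
\end{cor}

\begin{cor}\label{local}
Let $(M,g_0)$ be a closed negatively curved manifold, homotopy equivalent to a closed manifold covered by $S$. The negatively curved metrics $g$ on $M$ for which $(\tilde M,\tilde g)$ is almost-isometric to $(\tilde M,\tilde g_0)$ have only finitely many marked length spectra. Those which are sufficiently $C^\infty$-close to $g_0$ are isometric to $g_0$.
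\end{cor}

Finally, \cite[Question 4]{KLS} asks whether quasi-isometric groups always admit almost-isometric word metrics. There are incommensurable closed hyperbolic $3$-manifolds, so the following gives a negative answer.

\begin{cor}\label{groups}
If two torsion-free uniform lattices in $\Isom(S)$ have almost-isometric Cayley graphs for some finite generating sets, then they have isomorphic finite index subgroups.
\end{cor}

Theorem \ref{dichotomy} and its corollaries are proved in Section \ref{sec-dich}. Section \ref{sec-end} discusses the hypotheses and some remaining questions.

\section{\bf Preliminaries}\label{prelim}

\subsection{Almost-isometries}
A map $\phi:X\to Y$ is a \emph{$C$-almost-isometry} if its image is $C$-dense and $|d(\phi x,\phi x')-d(x,x')|\leq C$ for all $x,x'$. It induces an isomorphism $AI(X)\cong AI(Y)$. Almost-isometric Riemannian covers of closed manifolds have equal volume entropy \cite[Theorem 1.3]{KLS}. In particular, distinct rescalings of $S$ are not almost-isometric.

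An action is \emph{geometric} if it is isometric, properly discontinuous and cocompact. We do not require it to be free. A map $\phi$ of $\Gamma$-spaces is \emph{coarsely equivariant} if $\sup_{\gamma,x}d(\phi\gamma x,\gamma\phi x)<\infty$. Coarsely equivariant almost-isometries preserve the translation lengths $\tau_X(\gamma)=\lim_k d(x,\gamma^kx)/k$. For a closed Riemannian manifold $M$, the inequalities $k\tau_{\tilde M}(\gamma)\leq\mathcal L_M(\gamma^k)\leq d(x,\gamma^kx)$ give
\begin{equation}\label{stable}
\tau_{\tilde M}(\gamma)=\lim_k\mathcal L_M(\gamma^k)/k.
\end{equation}
In negative curvature, $\tau_{\tilde M}=\mathcal L_M$.

\subsection{Geodesics in $S$}
On any Riemannian $n$-manifold $X$, let $\varphi_t$ be the geodesic flow and $\alpha_X$ the canonical contact form on $T^1X$. Put $\Omega_X=\alpha_X\wedge(d\alpha_X)^{n-1}$, and let $\mu_X=|\Omega_X|$ be the Liouville measure.

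Let $\partial^2S$ be the space of pairs of distinct points in the sphere $\partial S$. Lattices in $G:=\Isom(S)$ act ergodically on $\partial^2S$ for the Lebesgue measure class. Let $\beta_\xi$ be the Busemann function which vanishes at a fixed basepoint and decreases towards $\xi$. It is smooth on $\partial S\times S$. The minimum
$$c(\xi,\eta)=\min_S(\beta_\xi+\beta_\eta)$$
is attained exactly on the geodesic $(\xi\eta)$, and $c$ is smooth on $\partial^2S$. Horoballs with distinct centers have compact intersection. So, by homogeneity, for each $R$ there is an $R'$ such that
\begin{equation}\label{horo}
y\in(\xi\eta),\quad \beta_\xi(y')\leq\beta_\xi(y)+R,\quad \beta_\eta(y')\leq\beta_\eta(y)+R\quad\Longrightarrow\quad d(y,y')\leq R'.
\end{equation}

A vector $w\in T^1_yS$ has smooth \emph{Hopf coordinates} $(\xi,\eta,s)$, where $\xi,\eta$ are its backward and forward endpoints and $s=\beta_\xi(y)$. Thus $w=\nabla\beta_\xi(y)$, and $\varphi_t$ adds $t$ to $s$. The function $\xi'\mapsto\beta_{\xi'}(y)+\beta_\eta(y)-c(\xi',\eta)$ has a minimum at $\xi$, so $\partial_\xi\beta_\xi(y)=\partial_\xi c(\xi,\eta)$. Differentiating $s=\beta_\xi(y)$ now gives
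\begin{equation}\label{contact}
\alpha_S=ds-\partial_\xi c\cdot d\xi.
\end{equation}
Since $d\alpha_S$ has rank $2n-2$, the map $J(\xi,\eta)=(\xi,\partial_\xi c(\xi,\eta))$ is a local diffeomorphism $\partial^2S\to T^*\partial S$.

\subsection{Quasi-isometries of $S$}\label{qi}
There is an $R_0$ such that, for every $y\in S$ and $\xi\in\partial S$, some ideal triangle with vertex $\xi$ has all three sides at distance $<R_0$ from $y$. This condition is open in the vertices, and such a triangle determines $y$ up to bounded error. The stability of quasi-geodesics therefore gives:
\begin{enumerate}
\item[(Q1)] Let $f_k,f$ be quasi-isometries of $S$ with common constants, and suppose $\partial f_k\to\partial f$ pointwise on a dense set. Then $\limsup_k d(f_ky,fy)$ is bounded in terms of those constants alone.
\end{enumerate}

Write $S=N\rtimes\R$ and $\partial S=N\cup\{\infty\}$, where $N$ is horospherical and $\R$ acts on $N$ by dilations. An automorphism $A$ of $N$ is \emph{graded} if it commutes with the dilations. It then extends to an automorphism $\hat A$ of $N\rtimes\R$. This is a bi-Lipschitz map of $S$, with boundary map $A$, and $\hat Az=A(z)\hat A$ for $z\in N$. Call $A$ \emph{conformal} if it induces a similarity of $N/[N,N]$. We use two classical theorems.
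\begin{enumerate}
\item[(Q2)] A finitely generated group quasi-isometric to $S$ acts geometrically on $S$ \cite{Tu,Ch,Pa}.
\item[(Q3)] The boundary map of a quasi-isometry $f$ of $S$ has a Pansu differential almost everywhere, which is a graded automorphism. If almost every differential is conformal, then $f$ is at bounded distance from an isometry \cite{Mos,Pa,KR}. Otherwise, therefore, there are $h_k,h_k'\in G$ such that $\partial(h_k'^{-1}fh_k)$ converges pointwise on $N$ to a nonconformal graded automorphism.
\end{enumerate}
The hypothesis $n\geq3$ is essential in (Q3).

\subsection{Dynamical and rigidity statements}
The identity component $G^0$ of $G$ is a simple group, and its Lie group automorphisms are the conjugations by elements of $G$. We also need the following.
\begin{enumerate}
\item[(R1)] (Ratner \cite{Ra}.) Let $\Delta$ be a lattice in a connected Lie group, and let $U$ be a subgroup generated by unipotent one-parameter subgroups. Then $\overline{\Delta U}=\Delta H$ for a closed connected subgroup $H\supset U$ in which $\Delta\cap H$ is a lattice.
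\item[(R2)] (Veech \cite{Ve}.) If $\Lambda_0<G^0$ is a uniform lattice, then every orbit of a horospherical subgroup in $\Lambda_0\backslash G^0$ is dense.
\item[(R3)] (Pesin theory \cite{Pe,PS}.) Consider a smooth volume preserving diffeomorphism of a closed manifold. Almost every point $v$ lies in a local unstable disc $W(v)$. Its tangent space at $v$ is the sum of the Oseledets spaces with positive exponent, and the diameters of its backward iterates tend to $0$. Any given null set meets $W(v)$ in a set of zero leaf volume, for almost every $v$.
\item[(R4)] (Besson--Courtois--Gallot \cite{BCG}; see also \cite{Ru} for the Cayley plane.) Let $M,M_0$ be closed oriented Riemannian $n$-manifolds with equal volume and equal volume entropy, and let $\tilde M_0=S$. Then every homotopy equivalence $M\to M_0$ is homotopic to an isometry.
\end{enumerate}

\section{\bf Proof of Theorem \ref{main} and an application}\label{sec-main}

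In this section $X=\tilde M$ and $\Gamma=\pi_1(M)$. After making the almost-isometry equivariant, we transfer the Busemann functions of $S$ to $X$. They select a closed set $\M\subset T^1X$ of minimizing geodesics, which maps onto $T^1S$. A convexity argument shows that this map has Jacobian one. The flow on $\M$ then has the Lyapunov exponents of $S$, and its unstable manifolds force $\M=T^1X$. This determines the volume of $M$, and (R4) applies.

The reduction to an equality of volumes, by way of the symplectic form, is Hamenst\"adt's strategy \cite{Ha}. The functions and lines we use come from weak KAM theory \cite{Fa}. The convexity argument adapts Minty's parametrization of monotone sets \cite{Mi}, which McCann, Pass and Warren \cite{MPW} used to prove rectifiability of optimal transport plans.

\subsection{Reduction to the equivariant case}
Suppose $X$ is almost-isometric to $S$. Then $AI(X)$ contains a copy of $G$, so it is uncountable. Theorem \ref{dichotomy}, whose proof does not use this section, gives a geometric $\Gamma$-action on $S$ and a coarsely equivariant almost-isometry from $X$ to a rescaling of $S$. By entropy, the scale factor is $1$. As in \cite{KLS}, restrict this map to a set of orbit representatives and extend it equivariantly. The result is an equivariant almost-isometry, so it suffices to prove the following.

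\begin{prop}\label{equiv}
Let $\Gamma$ act geometrically on $S$, and let $\phi:X\to S$ be an equivariant $C$-almost-isometry. Then there is an equivariant isometry $X\to S$.
\end{prop}

\subsection{Transferring the Busemann functions}
Call $u:X\to\R$ \emph{distance-like} if it is $1$-Lipschitz and $\min_{d(x,x')=t}u(x')=u(x)-t$ for all $x\in X$ and $t>0$. Every point is then the origin of a \emph{descending ray}, along which $u$ decreases at unit rate. Locally uniform limits of distance-like functions are distance-like. So is the pointwise minimum of a compact family of them.

\begin{lem}\label{busemann}
There are a constant $C_1$ and distance-like functions $b_\xi$, for $\xi\in\partial S$, such that:
\begin{enumerate}
\item $|b_\xi-\beta_\xi\circ\phi|\leq C_1$;
\item $b_{\gamma\xi}(\gamma x)-\beta_{\gamma\xi}(\gamma y)=b_\xi(x)-\beta_\xi(y)$ for all $\gamma\in\Gamma$, $x\in X$, $y\in S$;
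\item $(\xi,x)\mapsto b_\xi(x)$ is lower semicontinuous;
\item for all $\xi\neq\eta$, the function $b_\xi+b_\eta$ attains its minimum, which equals $c(\xi,\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $1$-Lipschitz functions, increasing in $k$, by
$$u^k_\xi(x)=\inf\{d(x,z)+\beta_\xi(\phi z)\;:\;\beta_\xi(\phi z)<-k\}.$$
Since $\beta_\xi$ is $1$-Lipschitz, $u^k_\xi(x)\geq\beta_\xi(\phi x)-C$. Choosing $\phi z$ within $C$ of a distant point on the ray from $\phi x$ to $\xi$ gives $u_\xi^k(x)\leq\beta_\xi(\phi x)+3C$. Hence $u_\xi=\lim_k u^k_\xi$ exists locally uniformly. Given $x$ and $t$, for large $k$ every admissible $z$ has $d(x,z)>t$, and then $u^k_\xi(x)=t+\min_{d(x,x')=t}u^k_\xi(x')$. So $u_\xi$ is distance-like. The family $u_\xi$ satisfies (2), because $\beta_{\gamma\xi}\circ\gamma-\beta_\xi$ is constant. It is Borel in $\xi$, because each $u^k_\xi(x)$ is upper semicontinuous in $\xi$.

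Let $\mathcal U$ be the compact space of pairs $(\xi,u)$ with $u$ distance-like and $|u-\beta_\xi\circ\phi|\leq3C$. For $(\xi,u),(\eta,u')\in\mathcal U$ with $\xi\neq\eta$, let $m=\inf_X(u+u')$. We claim that the infimum is attained, and that $m$ is a continuous function of the two pairs.

Write $c=c(\xi,\eta)$, and let $y\in(\xi\eta)$ be the point where $\beta_\xi=\beta_\eta=c/2$. We have $u+u'\geq c-6C$ everywhere, and $u+u'\leq c+8C$ at any point which $\phi$ sends within $C$ of $y$. Starting at any point, follow a descending ray of whichever of $u,u'$ is larger there. The sum does not increase and is bounded below, so we reach a point where $u=u'$. Thus the infimum can be taken over points $x$ with $u(x)=u'(x)\leq c/2+4C$. For these, \eqref{horo} with $R=7C$ bounds $d(\phi x,y)$. Locally in $(\xi,\eta)$, then, $m$ is a minimum over a fixed compact set, which proves the claim.

The Borel function $\min(u_\xi+u_\eta)-c(\xi,\eta)$ on $\partial^2S$ is $\Gamma$-invariant. By ergodicity it equals a constant $\kappa$ almost everywhere. Let $B\subset\mathcal U$ be the support of the image of Lebesgue measure under $\xi\mapsto(\xi,u_\xi)$. This compact set projects onto $\partial S$, and it is invariant under the action on $\mathcal U$ prescribed by (2). By the claim, $m=c+\kappa$ for \emph{every} pair of elements of $B$ lying over distinct points. Now
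$$b_\xi(x)=\min\{u(x):(\xi,u)\in B\}-\kappa/2$$
satisfies (1), (2) and (4). Property (3) follows from the compactness of $B$.
\end{proof}

\subsection{A semiconjugacy of geodesic flows}
By (3) and (4), the set
$$\mathcal R=\{(x,\xi,\eta)\in X\times\partial^2S\;:\;b_\xi(x)+b_\eta(x)=c(\xi,\eta)\}$$
is closed. On $\mathcal R$, the functions $b_\xi(x)$ and $b_\eta(x)$ are lower semicontinuous with continuous sum, so both are continuous.

Given $(x,\xi,\eta)\in\mathcal R$, take descending rays from $x$ for $b_\xi$ and for $b_\eta$. Along either ray, $b_\xi+b_\eta$ can neither increase nor decrease. Reversing the first ray and following it by the second gives a unit speed path $\ell$ with
\begin{equation}\label{calib}
b_\xi(\ell(t))=b_\xi(x)+t,\qquad b_\eta(\ell(t))=b_\eta(x)-t\qquad(t\in\R).
\end{equation}
As $b_\xi$ is $1$-Lipschitz, $\ell$ is a minimizing geodesic. It has no corner, however the rays were chosen. So $v=\dot\ell(0)$ is unique, and it is determined by $(x,\xi)$ alone. We write $\ell=\ell_v$. Conversely, $v$ determines $\xi$ and $\eta$: by (1) and \eqref{calib}, they are the limits $v^\mp$ of $\phi\ell_v(t)$ as $t\to\mp\infty$.

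Let $\M\subset T^1X$ be the set of all these vectors. Define $\pi:\M\to T^1S$ in Hopf coordinates by
$$\pi(v)=(\xi,\eta,b_\xi(x)).$$
The footpoint $y$ of $\pi(v)$ satisfies $\beta_\xi(y)=b_\xi(x)$ and $\beta_\eta(y)=b_\eta(x)$. By (1) and \eqref{horo}, $d(\phi x,y)$ is uniformly bounded. Hence the projection $\mathcal R\to X$ is proper. The injection $\mathcal R\to T^1X$ is continuous, since \eqref{calib} passes to limits in $\mathcal R$. Combining these observations with (2) and (4), we obtain:

\begin{lem}\label{semi}
The set $\M$ is closed, and invariant under $\Gamma$ and the flow. The map $\pi$ is continuous, proper and onto, and it commutes with $\Gamma$ and the flow. The footpoint map sends $\M_\xi=\{v\in\M:v^-=\xi\}$ homeomorphically onto a nonempty closed set $X_\xi\subset X$. The set $\{(x,\xi):x\in X_\xi\}$ is closed.
\end{lem}

\subsection{Comparing the Liouville measures}
A Lipschitz map on a compact subset of Euclidean space has a derivative at almost every point of that subset, computed from any local Lipschitz extension. Pullbacks below are taken in this sense.

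\begin{lem}\label{charts}
Every point of $\M$ has a compact neighborhood $V\subset\M$ with the following property. There is a homeomorphism $\sigma:Z\to V$ from a compact set $Z\subset\R^{2n-1}$ such that $\sigma$ and $\pi\sigma$ are Lipschitz, and $\sigma^*\Omega_X=(\pi\sigma)^*\Omega_S$ almost everywhere on $Z$.
\end{lem}

\begin{proof}
Work in local coordinates on $X$ and $\partial S$. For $v\in V$ corresponding to $(x,\xi,\eta)$, let $v^\flat$ be the dual covector, and put
$$q(v)=(x,\xi),\qquad p(v)=(v^\flat,\partial_\xi c(\xi,\eta)),\qquad s(v)=b_\xi(x).$$
Then $v$ is a smooth function of $(q,p)$. Since $J$ is a local diffeomorphism, $\pi(v)$ is a smooth function of $(q,p,s)$ when $V$ is small.

Fix $r>0$ smaller than the injectivity radius. If $v'\in V$ corresponds to $(x',\xi',\eta')$, then Lemma \ref{busemann}(4) and \eqref{calib} give
$$b_{\xi'}(x')\geq c(\xi',\eta)-b_\eta(x')\geq c(\xi',\eta)-b_\eta(x)+r-d(x',\ell_v(r)).$$
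Substituting $b_\eta(x)=c(\xi,\eta)-s(v)$, we find
$$s(v')-s(v)\geq c(\xi',\eta)-c(\xi,\eta)+r-d(x',\ell_v(r)).$$
For $V$ small, the right side is smooth in $(x',\xi')$, with second derivatives bounded uniformly in $v$. At $q(v)$ it has value $0$ and differential $p(v)$. So it is at least $p(v)\cdot(q(v')-q(v))-\frac\lambda2|q(v')-q(v)|^2$ for some constant $\lambda$. With $P=p+\lambda q$ and $h=s+\frac\lambda2|q|^2$, this reads
$$h(v')\geq h(v)+P(v)\cdot(q(v')-q(v)).$$
Consequently the finite convex function
$$H(Q)=\max_{v\in V}\{h(v)+P(v)\cdot(Q-q(v))\},\qquad Q\in\R^{2n-1},$$
has value $h(v)$ at $q(v)$, and $P(v)$ belongs to its subdifferential $\partial H(q(v))$.

Consider the Moreau envelope $e(z)=\min_Q\{H(Q)+\frac12|z-Q|^2\}$. By \cite{Mor}, the minimizer $\hat q(z)$ is the unique solution of $z-\hat q\in\partial H(\hat q)$, the map $\hat q$ is $1$-Lipschitz, and $e$ is $C^1$ with gradient $\hat P=z-\hat q$. Put $\hat h=H\circ\hat q=e-\frac12|\hat P|^2$. Almost everywhere on $\R^{2n-1}$, the derivative of $\hat P$ is symmetric, and so
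\begin{equation}\label{lagr}
d\hat h=\hat P\cdot d\hat q,\qquad \sum_i d\hat P_i\wedge d\hat q_i=\sum_i d\hat P_i\wedge dz_i=0.
\end{equation}

Let $z(v)=q(v)+P(v)$ and $Z=z(V)$. The values of $\hat q,\hat P,\hat h$ at $z(v)$ are $q(v),P(v),h(v)$. Hence $z$ is a continuous injection, and $q,p,s$ are Lipschitz functions of $z\in Z$. It follows that $\sigma=z^{-1}$ and $\pi\sigma$ are Lipschitz. Writing $p=(p_1,p_2)$, the identities \eqref{lagr} become
$$p_1\cdot dx=ds-p_2\cdot d\xi,\qquad dp_1\wedge dx=-dp_2\wedge d\xi$$
almost everywhere on $Z$. By \eqref{contact}, these say that $\sigma^*\alpha_X=(\pi\sigma)^*\alpha_S$ and $\sigma^*(d\alpha_X)=(\pi\sigma)^*(d\alpha_S)$. Taking exterior products finishes the proof.
\end{proof}

Apply the area formula \cite[3.2.3]{Fe} to $\sigma$ and to $\pi\sigma$, and sum over a countable partition subordinate to these charts. For every Borel set $E\subset\M$ we get
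\begin{equation}\label{area}
\mu_X(E)=\int_{T^1S}\#\big(E\cap\pi^{-1}(w)\big)\,d\mu_S(w).
\end{equation}
In particular, $\M$ has positive measure, and $\pi$ sends null sets to null sets.

\subsection{Every geodesic is minimizing}

\begin{lem}\label{interior}
For almost every $v\in\M$, the footpoint of $v$ is an interior point of $X_{v^-}$.
\end{lem}

\begin{proof}
In each chart, the set where $D\sigma$ is invertible is covered by countably many Borel sets on which $\sigma$ is bi-Lipschitz \cite[3.2.2]{Fe}. The rest of $Z$ has null image. So $\pi$ is Lipschitz on each of countably many sets which cover almost all of $\M$. At almost every $v\in\M$ it therefore has an approximate differential $\Pi_v=D(\pi\sigma)(D\sigma)^{-1}$. By Lemma \ref{charts}, $\Pi_v$ is invertible. Uniqueness of approximate differentials gives
$$\Pi_{\varphi_tv}\circ D\varphi_t=D\varphi_t\circ\Pi_v.$$
The function $\|\Pi_v\|+\|\Pi_v^{-1}\|$ is measurable and $\Gamma$-invariant. By Poincar\'e recurrence in $\Gamma\backslash\M\subset T^1M$, on almost every orbit it is bounded along a sequence of times tending to infinity. Computing along these times, we see that the Lyapunov exponents at almost every $v\in\M$ are those of the geodesic flow of $S$. Exactly $n-1$ of them are positive.

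Apply (R3) to $\varphi_1$ on $T^1M$. For almost every $v\in\Gamma\backslash\M$, the backward recurrent points are dense in the $(n-1)$-disc $W(v)$. The backward orbit of such a point approaches the closed set $\Gamma\backslash\M$, so the point belongs to that set. Hence $W(v)\subset\Gamma\backslash\M$.

Lift $v$ and $W(v)$ to $T^1X$. The geodesics tangent to the lifted disc are backward asymptotic to $\ell_v$, so the disc lies in $\M_{v^-}$. The flow direction has exponent zero and is not tangent to $W(v)$ at $v$. Flowing a small subdisc thus produces an open $n$-disc in $\M_{v^-}$ through $v$. The footpoint map is injective on this disc by Lemma \ref{semi}, so its image is open by invariance of domain.
\end{proof}

\begin{lem}\label{all}
We have $X_\xi=X$ for every $\xi$, and $\M=T^1X$.
\end{lem}

\begin{proof}
Let $\E$ consist of those $v\in\M$ whose footpoint lies on the topological boundary of $X_{v^-}$. It is Borel, because for each $j$ the condition $B(x,1/j)\subset X_\xi$ is closed in $(x,\xi)$. It is $\Gamma$-invariant. It is also flow invariant, because $\varphi_t$ induces a homeomorphism of $X_\xi$, which preserves the interior by invariance of domain. By Lemma \ref{interior} and \eqref{area}, $\pi(\E)$ is null. Each $\E\cap\M_\xi$ is closed and $\pi$ is proper, so $\pi(\E)$ meets each strong unstable leaf $\{(\xi,\cdot,s)\}$ of $T^1S$ in a closed set.

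Give each such leaf the path metric of its horosphere. Let $\delta(w)\in[0,\infty]$ be the distance from $w$ to $\pi(\E)$ within the leaf of $w$. This function is $\Gamma$-invariant, and it is measurable because its strict sublevel sets are continuous images of Borel sets. By the previous paragraph, $\delta>0$ almost everywhere. If $-a^2<0$ is an upper bound for the curvature of $S$, then
$$\delta(\varphi_tw)\geq e^{at}\delta(w)\qquad(t\geq0).$$
Poincar\'e recurrence in $\Gamma\backslash T^1S$ forces $\delta=\infty$ almost everywhere. By flow invariance, $X_\xi$ has empty boundary for almost every $\xi$. As $X$ is connected, $X_\xi=X$ for these $\xi$. The last assertion of Lemma \ref{semi} extends this to every $\xi$.

Now fix $x$. The map $v\mapsto v^-$ is a continuous bijection from the compact set $\M\cap T^1_xX$ onto $\partial S$. That set is therefore a topological $(n-1)$-sphere inside the $(n-1)$-sphere $T^1_xX$. By invariance of domain, the two coincide.
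\end{proof}

\subsection{Concluding the proof}
All geodesics of $X$ minimize, so $X$ is diffeomorphic to $\R^n$ and $\Gamma$ is torsion-free. Thus $\Gamma$ acts freely on $S$, and $M$ is homotopy equivalent to the manifold $M_0=\Gamma\backslash S$. Let $f:X\to S$ be an equivariant lift of a homotopy equivalence.

\begin{lem}\label{volume}
$Vol(M)=Vol(M_0)$.
\end{lem}

\begin{proof}
Recording the footpoint and the backward endpoint gives equivariant homeomorphisms $T^1X\cong X\times\partial S$ and $T^1S\cong S\times\partial S$. The map $\pi$ preserves the second coordinate. Geodesic homotopy in the first coordinate deforms it equivariantly to $f\times\mathrm{Id}$, which has an equivariant homotopy inverse. So $\pi$ descends to a homotopy equivalence $T^1M\to T^1M_0$. For the orientations $\Omega_X,\Omega_S$, its degree is $\pm1$.

Since $\M=T^1X$, invariance of domain shows that each chart $\sigma$ parametrizes the interior of $V$ by an open subset of $\R^{2n-1}$. Wherever this homeomorphism has an invertible derivative, its inverse is differentiable at the image point. So, off a null set, $\pi$ is differentiable in the ordinary sense and $\pi^*\Omega_S=\Omega_X$. That null set has null image. Hence for almost every $w$, each point of $\pi^{-1}(w)$ is isolated and has local degree $+1$. The number of these points is the degree, so it equals $1$. Now \eqref{area} shows that $T^1M$ and $T^1M_0$ have equal Liouville volume.
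\end{proof}

The volume entropies of $M$ and $M_0$ also agree, since $X$ and $S$ are almost-isometric. Apply (R4), passing to orientation covers if necessary. We obtain an isometry $\Phi:X\to S$ which is equivariant for a subgroup of index at most two, and hence at bounded distance from $\phi$. For any $\gamma\in\Gamma$, the isometries $\gamma\Phi\gamma^{-1}$ and $\Phi$ are then at bounded distance, so they are equal. This proves Proposition \ref{equiv} and Theorem \ref{main}. \qed

\subsection{Application -- the marked length spectrum}

\begin{proof}[Proof of Corollary \ref{mls}]
Let $\Gamma$ act on $S$ through $\rho$. By \eqref{stable}, $\tau_X=\tau_S$. Two geometric actions of a non-elementary torsion-free hyperbolic group on geodesic spaces, with equal translation lengths, have orbit metrics which differ by a bounded amount \cite{Fu}. The correspondence between orbits therefore extends to an equivariant almost-isometry $X\to S$, and Proposition \ref{equiv} applies.
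\end{proof}

\section{\bf Proof of Theorem \ref{dichotomy} and applications}\label{sec-dich}

In this section $X$ and $\Gamma$ are as in Theorem \ref{dichotomy}. We view an almost-isometry of $X$ as a quasi-isometry of $S$, and differentiate it at infinity. If a differential is not conformal, Ratner's theorem produces so many almost-isometries that $X$ is coarsely two-point homogeneous. Zooming in at a point of differentiability goes back to Mostow \cite{Mos}. Its use for structures invariant under lattices follows Schwartz \cite{Sc} and Biswas \cite{Bi}.

\subsection{Pulling back the metric}
Fix any geometric action of $\Gamma$ on $S$; one exists by (Q2). Let $\Lambda<G$ be the image of $\Gamma$, and put $\Lambda_0=\Lambda\cap G^0$. The \v Svarc--Milnor lemma gives a coarsely equivariant quasi-isometry $j:S\to X$. Choose $x_0\in X$ and a continuous compactly supported function $\chi\geq0$ on $S$ with $\sum_\gamma\chi(\gamma^{-1}y)=1$. Then
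$$D(y,y')=\sum_{\gamma,\gamma'\in\Gamma}\chi(\gamma^{-1}y)\,\chi(\gamma'^{-1}y')\,d_X(\gamma x_0,\gamma'x_0)$$
is continuous, symmetric and $\Lambda$-invariant, and it differs from $d_X(jy,jy')$ by a bounded amount. Since $j$ is a quasi-isometry and quasi-geodesics in $X$ are stable, there is a $K$ with
\begin{align}
|D(y,z)-D(y',z)|&\leq K(1+d(y,y')),\label{lip}\\
|D(y,y')+D(y',y'')-D(y,y'')|&\leq K\qquad\text{for }y'\in[y,y''].\label{add}
\end{align}

Define the \emph{distortion} of a map $f:S\to S$ by
$$\dis f=\sup_{y,y'}|D(fy,fy')-D(y,y')|.$$
It is subadditive under composition and lower semicontinuous under pointwise limits. It is unchanged by inversion, and by composition with elements of $\Lambda$. Conjugation by $j$ identifies $AI(X)$ with the group of classes of quasi-isometries of $S$ of finite distortion. Call $D$ \emph{standard} if $D-a\,d$ is bounded for some $a>0$. In that case, alternative (1) of Theorem \ref{dichotomy} holds.

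\begin{lem}\label{standard}
If $\dis$ is bounded on $G^0$, then $D$ is standard.
\end{lem}

\begin{proof}
Let $\psi(t)=D(\ell(0),\ell(t))$ for a fixed geodesic ray $\ell$. The group $G^0$ is transitive on pairs of points at a given distance, so $D-\psi\circ d$ is bounded. By \eqref{add}, $\psi(s+t)-\psi(s)-\psi(t)$ is bounded. Hence $\lim_k2^{-k}\psi(2^kt)$ exists, is additive, and differs from $\psi$ by a bounded amount. Being locally bounded, it equals $at$ for some $a$. Finally $a>0$, since $j$ is a quasi-isometry.
\end{proof}

\emph{For the rest of the proof, assume that $D$ is not standard.}

\subsection{Almost-isometries are conformal at infinity}

\begin{lem}\label{ratner}
Let $F$ be a homeomorphism of $S$ with $\dis F<\infty$. Let $V,V'$ be two horospherical subgroups, or let $V=V'=G^0$. Suppose $\theta:V\to V'$ is a Lie group isomorphism with $Fv=\theta(v)F$ for all $v\in V$. Then $\theta$ extends to an automorphism of $G^0$ whose graph meets $\Lambda_0\times\Lambda_0$ in a lattice of that graph.
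\end{lem}

\begin{proof}
Let $\Delta=\Lambda_0\times\Lambda_0$, and let $U$ be the graph of $\theta$. The set
$$\{(h,h')\in G^0\times G^0\;:\;\dis(h'Fh^{-1})\leq\dis F\}$$
is closed and contains $\Delta U$. So it contains $\overline{\Delta U}=\Delta H$, where $H$ is given by (R1). The set $\Delta\backslash\Delta H$ is compact, so by (R2) it projects onto both factors $\Lambda_0\backslash G^0$. Each projection of $H$ is thus a Lie subgroup of countable index in $G^0$, and so equals $G^0$. As $G^0$ is simple, Goursat's lemma shows that $H$ is either $G^0\times G^0$ or the graph of an automorphism. In the first case,
$$\dis h'\leq\dis(h'F)+\dis(F^{-1})\leq2\dis F$$
for every $h'\in G^0$, contrary to Lemma \ref{standard}.
\end{proof}

\begin{lem}\label{conformal}
Every quasi-isometry $f$ of $S$ with $\dis f<\infty$ is at bounded distance from an isometry.
\end{lem}

\begin{proof}
Suppose not. By (Q3), the boundary maps of some sequence $f_k=h_k'^{-1}fh_k$ converge to a nonconformal graded automorphism $A$. After passing to a subsequence, write $h_k=\lambda_kg_k$ and $h_k'=\lambda_k'g_k'$, with $\lambda_k,\lambda_k'\in\Lambda$, $g_k\to g$ and $g_k'\to g'$. Put $F=g'\hat Ag^{-1}$. The maps
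$$F_k=g_k'f_kg_k^{-1}=\lambda_k'^{-1}f\lambda_k$$
all have distortion $\dis f$. By (Q1), $\limsup_k d(F_ky,Fy)$ is bounded independently of $y$. So \eqref{lip} gives $\dis F<\infty$.

Apply Lemma \ref{ratner} with $V=gNg^{-1}$, $V'=g'Ng'^{-1}$ and $\theta(gzg^{-1})=g'A(z)g'^{-1}$. It follows that $A$ extends to an automorphism of $G^0$. Thus $A$ is conjugation by an isometry which normalizes $N$, and hence fixes $\infty$. Such an isometry acts on $N/[N,N]$ by a similarity. This contradicts the choice of $A$.
\end{proof}

We have now identified $AI(X)$ with the group $L=\{g\in G:\dis g<\infty\}$.

\subsection{Discreteness}

\begin{lem}\label{uniform}
The function $\dis$ is bounded on $L$.
\end{lem}

\begin{proof}
Let $g\in L$. Lemma \ref{ratner}, with $F=g$ and $V=G^0$, shows that $\Lambda'=\Lambda_0\cap g^{-1}\Lambda_0g$ is a lattice. The function $e(y,y')=D(gy,gy')-D(y,y')$ is bounded, continuous, symmetric and $\Lambda'$-invariant. It satisfies \eqref{lip} and \eqref{add} with constant $2K$. Below, $\approx$ means equality up to an error which depends only on $K$ and $S$, and not on $g$.

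Let $E(y,\xi)=\limsup e(y,z)$, as $z\to\xi$ along the ray $[y,\xi)$. By \eqref{add},
\begin{equation}\label{cobound}
E(y,\xi)\approx e(y,y')+E(y',\xi)\qquad\text{for }y'\in[y,\xi).
\end{equation}
The distance between asymptotic rays is nonincreasing, so \eqref{lip} gives $E(y,\xi)\approx E(y',\xi)$ whenever $d(y,y')\leq R_0$, with $R_0$ as in Section \ref{qi}. For $y,y'\in(\xi\eta)$, apply \eqref{cobound} towards both ends and use the symmetry of $e$. This gives
$$E(y,\xi)+E(y,\eta)\approx E(y',\xi)+E(y',\eta).$$
The supremum of this sum over $y\in(\xi\eta)$ is a $\Lambda'$-invariant function on $\partial^2S$. It is measurable, since its strict superlevel sets are projections of Borel sets. By ergodicity it equals a constant $2\kappa$ almost everywhere.

By Fubini's theorem, almost every $\xi$ has the following property: for almost every $(\eta,\zeta)$, the supremum is $2\kappa$ on all three sides of the triangle $\xi\eta\zeta$. Fix such a $\xi$ and any $y\in S$. We may choose such a triangle with all its sides within $R_0$ of $y$. The three pairwise sums of $E(y,\xi),E(y,\eta),E(y,\zeta)$ are then $\approx2\kappa$, and so $E(y,\xi)\approx\kappa$. Now \eqref{cobound} gives $e(y,y')\approx0$ whenever $y'\in[y,\xi)$ for one of these $\xi$. Such pairs are dense in $S\times S$, so $\dis g\approx0$.
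\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Suppose $D$ is not standard. By Lemma \ref{uniform} and lower semicontinuity, $L$ is closed in $G$. Its Lie algebra is normalized by $\Lambda_0$, so it is an ideal by the Borel density theorem. Lemmas \ref{standard} and \ref{uniform} show that $L$ does not contain $G^0$. Hence $L$ is discrete. It contains $\Lambda$, so it is a uniform lattice in which $\Lambda$ has finite index, and (2) holds. The two alternatives exclude each other, since $AI(X)$ is uncountable in case (1).
\end{proof}

Note that the action on $S$ was arbitrary. So in case (1), $D$ is standard for \emph{every} geometric action of $\Gamma$ on $S$.

\subsection{Application -- pairs of Riemannian metrics}

\begin{proof}[Proof of Corollary \ref{virtual}]
Since $\phi$ identifies $AI(\tilde M_1)$ with $AI(\tilde M_2)$, the same alternative of Theorem \ref{dichotomy} holds for both spaces. In case (1), Theorem \ref{main} shows that both are isometric to the same rescaling of $S$. In case (2), the torsion-free groups $\pi_1(M_i)$ embed with finite index in this common group. Their intersection gives an isomorphism $\theta$ of finite index subgroups such that $\phi\gamma$ is at bounded distance from $\theta(\gamma)\phi$. By (Q1), applied to constant sequences, the bound does not depend on $\gamma$.

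If the $M_i$ are negatively curved, the corresponding finite covers have the same marked length spectrum. In dimension three, geometrization and Mostow rigidity show that $\theta$ is induced by a diffeomorphism. The MLS Conjecture would then make these covers isometric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Take $X=(\tilde M,\tilde g_0)$ and $\Gamma=\pi_1(M)$, and fix a geometric action of $\Gamma$ on $S$. Let $g$ be as in the statement. In case (1), the marked length spectra of $g$ and $g_0$ are both multiples of $\tau_S$. The factors are determined by the entropies, so they agree.

In case (2), an almost-isometry from $(\tilde M,\tilde g)$ to $X$ gives an embedding $\theta:\Gamma\to L$ with finite index image. By (Q1), the induced map $(\tilde M,\tilde g)\to S$ is coarsely $\theta$-equivariant, so
$$\mathcal L_{(M,g)}(\gamma)=\lim_kD(y,\theta(\gamma)^ky)/k.$$
By Mostow rigidity, $\theta(\Gamma)$ and $\Lambda$ have the same covolume, and hence the same index in $L$. The finitely generated group $L$ has finitely many subgroups of that index, and $\mathrm{Out}(\Gamma)$ is finite. So there are finitely many $\theta$ up to inner automorphisms of $\Gamma$, and finitely many marked length spectra.

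Each $\mathcal L_{(M,g)}(\gamma)$ is continuous in $g$. By finiteness, those $g$ close to $g_0$ have the marked length spectrum of $g_0$. Guillarmou and Lefeuvre \cite[Theorem 1]{GL} proved that a metric with this property is isometric to $g_0$ if it is sufficiently $C^k$-close to $g_0$, where $k$ depends only on $n$.
\end{proof}

\subsection{Application -- word metrics}

\begin{proof}[Proof of Corollary \ref{groups}]
Translation lengths in a Cayley graph of a hyperbolic group lie in a discrete subgroup of $\R$ \cite[III.$\Gamma$.3.17]{BH}. The lengths of closed geodesics in a closed negatively curved manifold do not, because the number of primitive ones of length at most $T$ is asymptotic to $e^{hT}/hT$, where $h$ is the entropy \cite{Ma}. So alternative (1) fails for both Cayley graphs. Both lattices therefore embed with finite index in the same group of almost-isometries.
\end{proof}

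\section{\bf Concluding remarks}\label{sec-end}

Each hypothesis of Theorem \ref{main} is needed. The statement fails for $n=2$ by \cite{LSvL}. It fails if $M$ may have larger dimension than $S$, as one sees by multiplying a compact quotient of $S$ by a round $2$-sphere. It also fails without a compact quotient, since a compactly supported change of metric preserves the almost-isometry class.

Our arguments require a quasi-isometry to $S$. They do not treat the other CAT($-1$) spaces considered in \cite{KLS}, such as Fuchsian buildings, and they do not settle Question \ref{q1} in general. Two natural problems remain.

\begin{ques}
Let $M$ be a closed negatively curved manifold of dimension at least four which is not locally symmetric. Does $\pi_1(M)$ have finite index in $AI(\tilde M)$?
\end{ques}

Theorems \ref{main} and \ref{dichotomy} give a positive answer when $M$ is homotopy equivalent to a locally symmetric manifold.

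\begin{ques}
Does Theorem \ref{main} hold for irreducible symmetric spaces of noncompact type and higher rank, or for $\R^n$ with $n\geq3$?
\end{ques}

In the Euclidean case all Lyapunov exponents vanish, so Lemmas \ref{interior} and \ref{all} would need a different proof.

\end{document}
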